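\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
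\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\bD}{\mathbf D}
\newcommand{\bN}{\mathbf N}
\newcommand{\bg}{\mathbf g}
\allowdisplaybreaks[2]
\title{Total variation universality of the whole spectrum\\ of the log-concave ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $H$ be the sample covariance matrix of $N$ independent copies of an isotropic log-concave vector $q\in\R^M$, with $M/N$ bounded away from $0$, $1$ and $\infty$. We prove that the joint law of all eigenvalues of $H$ is universal in total variation, up to a common scale factor. More precisely, $H$ can be coupled with a Gaussian Wishart matrix $W$ so that, with probability $1-N^{-c}$, the spectrum of $H$ is exactly proportional to that of $W+\frac{\theta-2}{2M}W^2$, where $\theta=\Var(|q|^2)/M$. No symmetry, independence of coordinates or smoothness of the density is required, so the result covers the uniform measure on every isotropic convex body. The Tracy--Widom law and the universality of bulk gaps and of extreme gaps follow at once. The proof combines a martingale interpolation with an optimal bound for four-tensors evaluated on eigenvectors.
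\end{abstract}

\section{Introduction}

\subsection{Background and matrix model.}

Let $q\in\R^M$ have a log-concave density and be isotropic, that is, $\E q=0$ and $\E qq^T=I$. The basic example is a uniform point in an isotropic convex body. Let the columns of $X=(q_1,\ldots,q_N)$ be independent copies of $q$. The \emph{log-concave ensemble} is the matrix
\begin{equation}\label{eq:model}
H\equiv H(X):=\frac1N XX^T,\qquad y:=\frac MN .
\end{equation}
Its nonzero eigenvalues are $\lambda_1\ge\dots\ge\lambda_r$, where $r=M\wedge N$. If $X^w$ has independent standard Gaussian entries, then $W=H(X^w)$ is a Wishart matrix, with nonzero eigenvalues $\mu_1\ge\dots\ge\mu_r$.

The spectra of $H$ and $W$ have been compared one statistic at a time. Pajor and Pastur~\cite{PP} extended the Marchenko--Pastur (MP) law~\cite{MP} to $H$. Gu\'edon, Lytova, Pajor and Pastur~\cite{GLPP} proved a central limit theorem for linear statistics under unconditionality and further moment hypotheses. Building on~\cite{PY}, Bao and Xu~\cite{BX} proved eigenvalue rigidity, and showed for unconditional $q$ that $\lambda_1$ has the same Tracy--Widom limit as $\mu_1$~\cite{Johnstone}. Chen and Lyu~\cite{CL} recently removed unconditionality. Independently, Ma, Fan and Misiakiewicz~\cite{MFM} obtained the joint limit of finitely many eigenvalues at each regular edge. The last two papers allow a general population covariance and need only concentration of quadratic forms; they rest on the local laws of~\cite{FMPW,MM}.

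Behind these results lies a single question: how much of the law of $q$ can be seen in the spectrum at all? This is a question about the total variation distance between joint laws of $r$ eigenvalues. We answer it for the spectrum normalized by its trace. Only one number is visible, namely the thin-shell variance
\begin{equation}\label{eq:theta}
\theta\equiv\theta(q):=\frac1M\Var(|q|^2).
\end{equation}

Two earlier kinds of total variation estimates should be mentioned. Bubeck and Ganguly~\cite{BG} compared the off-diagonal part of $H$ with a Gaussian symmetric matrix, for independent log-concave entries and $N$ much larger than $M^3$. For independent entries with smooth densities, the reverse heat flow of~\cite{EPRSY} approximates the law of the matrix by a Gaussian-divisible law. Neither applies to a general convex body in the proportional regime. Already for the cube, Gaussian noise of variance $t$ added to $X$ is detected as soon as $t\gg N^{-4}$.

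\subsection{Main results.}

\begin{assumption}\label{ass}
\begin{enumerate}
\item[(i)] \textit{(On $q$)} The columns of $X$ are independent copies of an isotropic log-concave vector $q\in\R^M$.
\item[(ii)] \textit{(On $y$)} For a fixed $\omega\in(0,1/2]$ we have $\omega\le y\le\omega^{-1}$ and $|y-1|\ge\omega$.
\end{enumerate}
\end{assumption}

In the two theorems, $c>0$ and $N_0$ depend only on $\omega$, and $N\ge N_0$. In particular the estimates are uniform in $q$.

\begin{theorem}[Universality of the whole spectrum]\label{thm:coupling}
Under Assumption~\ref{ass}, there is a coupling of $H$ and $W$ such that, with probability at least $1-N^{-c}$,
\begin{equation}\label{eq:coupling}
\lambda_i=\varrho\Bigl(\mu_i+\frac{\theta-2}{2M}\,\mu_i^2\Bigr)\qquad\text{for all }1\le i\le r .
\end{equation}
The common factor $\varrho=\Tr H/\Tr\bigl(W+\frac{\theta-2}{2M}W^2\bigr)$ satisfies $\varrho=1+O_\Prob(N^{-1})$.
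\end{theorem}

We deduce this from a formula for the likelihood ratio. Let $\widehat\lambda(H)=M(\lambda_1,\dots,\lambda_r)/\Tr H$ be the normalized spectrum. Define
\begin{equation}\label{eq:john}
U:=\frac12\Bigl[N\Bigl(\frac1M\sum_i\widehat\lambda_i^2-1\Bigr)-M-1\Bigr],\qquad
\alpha:=\frac{\theta-2}2,\qquad
\ell(\widehat\lambda):=e^{\alpha U-\alpha^2/2}\,\mathbf 1_{\{|U|\le(\log N)^{2/3}\}}.
\end{equation}
Here $U$ is John's sphericity statistic~\cite{John}, standardized for Gaussian data.

\begin{theorem}[Likelihood ratio]\label{thm:LR}
Under Assumption~\ref{ass}, let $g:\R^r\times\R\to[-1,1]$ be measurable, and $1$-Lipschitz in its last variable. Let $\zeta$ be a standard Gaussian variable independent of $W$. Then
\begin{equation}\label{eq:LR}
\Bigl|\E\, g\Bigl(\widehat\lambda(H),\frac{\Tr H-M}{\sqrt y}\Bigr)
-\E\Bigl[\ell\bigl(\widehat\lambda(W)\bigr)\,g\bigl(\widehat\lambda(W),\sqrt\theta\,\zeta\bigr)\Bigr]\Bigr|\le N^{-c}.
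\end{equation}
\end{theorem}

No regularity of $g$ in $\widehat\lambda$ is assumed. Thus John's statistic is asymptotically sufficient: the rest of the normalized spectrum carries no information about $q$.

\begin{corollary}\label{cor}
Under Assumption~\ref{ass}, the laws of $\widehat\lambda(H)$ and $\widehat\lambda(W)$ are mutually contiguous. Moreover, in the coupling of Theorem~\ref{thm:coupling},
\[
\max_{i\le r}|\lambda_i-\mu_i|=O_\Prob(N^{-1}),\qquad
\max_{i<r}\Bigl|\frac{\lambda_i-\lambda_{i+1}}{\mu_i-\mu_{i+1}}-1\Bigr|=O_\Prob(N^{-1}).
\]
\end{corollary}

The first bound transfers the Tracy--Widom and Airy limits at both edges from $W$ to $H$. The second shows that any fixed number of gaps at prescribed indices, and the smallest and largest gaps in any range of indices, have the same limit laws as for $W$.

\begin{remark}
The normalization by the trace cannot be dropped from the contiguity statement: for the Euclidean ball $\theta\to0$, and $\Tr H$ fluctuates on a smaller scale than $\Tr W$. The trace itself is compared only through Lipschitz test functions. Log-concavity cannot be replaced by concentration of quadratic forms, which allows discrete laws. We do not treat general population covariances or the case $y\to1$, and we do not optimize $c$.
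\end{remark}

\subsection{Proof strategy.}

We connect $X$ to a matrix $X(T)$ with a Gaussian component of variance of order $T=N^{-\varepsilon_0}$. To define $X(t)$, we observe each column through Gaussian noise of variance $t$, replace it by its conditional mean, and restore the covariance with a fresh Gaussian vector. This uses Eldan's stochastic localization~\cite{Eldan}, in the spirit of the martingale embeddings of~\cite{EMZ}. For a bounded function $g$ of the spectrum, the time derivative of $\E g(X(t))$ has the form $\E\Tr(\cD\nabla^2f)$. Here $f$ is a Gaussian smoothing of $g$, so $\|\nabla^2f\|_\HS\lesssim1/t$. As in the semigroup form of Stein's method~\cite{LNP}, this singularity costs only a logarithm. The random operator $\cD$ is centered, and log-concavity makes its Hilbert--Schmidt norm smaller than the trivial value $N$ by a power of $t$.

The main task is to gain the remaining factor $N$. By invariance, $\nabla^2f$ sees only $O(N^2)$ of the roughly $N^4$ entries of $\cD$ in the basis of singular vectors. These entries are four-tensors evaluated on eigenvectors. We prove that they are as small as they would be in a uniformly random basis. This is a tensor form of eigenstate thermalization~\cite{CES}. Its proof removes columns one at a time, as in~\cite{MP}, and moves the spectral parameters along the characteristics of the MP equation; see~\cite{vSW,MM} for continuous versions of this idea. The tensors depend on the matrix itself, so we split the columns in two halves and leave untouched the half that defines the tensor.

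At time $T$, the smoothed function $f$ depends essentially on $T^{-O(1)}$ linear statistics. Their joint law is found by Stein's method with Chebyshev polynomials, as was done for $\beta$-ensembles in~\cite{LLW}.

\subsection{Notations and conventions.}

We use $|\cdot|$, $\|\cdot\|_\op$ and $\|\cdot\|_\HS$ for the Euclidean, operator and Hilbert--Schmidt norms, and $\|\cdot\|_p$ for the $L^p$ norm. For a matrix, $|A|=(A^*A)^{1/2}$. We write $a\lesssim b$ for $a\le Cb$. The notation $a\prec b$, or $a=O_\prec(b)$, means that $\Prob(|a|>N^\epsilon b)\le N^{-D}$ for all fixed $\epsilon,D>0$ and large $N$, uniformly in all parameters. An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$. For a random scalar or tensor, $A=O_2(b)$ means $\E\|A\|_\HS^2\prec b^2$. The quantities whose expectations we estimate have moments bounded by powers of $N$. We may therefore restrict these expectations to overwhelming events, and we do so without comment.

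\subsection{Organization.}

Section~\ref{sec:prelim} collects the inputs and defines the interpolation. Section~\ref{sec:main} proves the main results from an eigenvector estimate and a result on Gaussian-divisible matrices. These are established in Sections~\ref{sec:eth} and~\ref{sec:div}. The two appendices contain the bounds on the interpolation and on the tensors that it produces.

\section{Preliminaries}\label{sec:prelim}

\subsection{Settings.}

By the Kannan--Lov\'asz--Simonovits theorem~\cite[Theorem~1.1]{BKL}, every isotropic log-concave $q$ satisfies the Poincar\'e inequality $\Var F(q)\le C\E|\nabla F(q)|^2$ with a universal $C$. In particular $\theta\lesssim1$. We call $\xi\in\R^M$ \emph{regular} if it is isotropic and satisfies a Poincar\'e inequality with constant $O(1)$. The standard $L^p$ form of this inequality gives
\begin{equation}\label{eq:qf}
\|\xi^TA\xi-\Tr A\|_p\le C_p\|A\|_\HS,\qquad A\in\C^{M\times M},\quad p\ge2 .
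\end{equation}

Let $Q$ be a $j$-linear map on $\R^M$ with values in a Hilbert space. Let $[Q]^2$ be the sum of the squared Hilbert--Schmidt norms of $Q$ and of all tensors obtained by tracing disjoint pairs of its slots. Given an orthonormal basis $(e_k)$, let $Q_{s,k}$ denote $Q$ with $e_k$ inserted in slot $s$.

\begin{lemma}\label{lem:poly}
Let $\xi$ be regular. Then $\|Q(\xi,\dots,\xi)\|_2\lesssim[Q]$ for $j\le2$, and
\begin{equation}\label{eq:poly}
\|Q(\xi,\dots,\xi)\|_2\lesssim[Q]+\sum_{s,k}[Q_{s,k}]\qquad\text{for }j=3,4.
\end{equation}
Moreover, let $\cK$ be the operator on symmetric matrices defined by
$\Tr(A'\cK A)=\Cov(\xi^TA\xi,\xi^TA'\xi)-2\Tr AA'$. Then $\|\cK\|_\op\lesssim1$ and $\|\cK\|_\HS^2\lesssim M$.
\end{lemma}

\begin{proof}
For $j\le2$ the mean is zero or a trace, and the variance is bounded by the Poincar\'e inequality. Applying this to the gradient shows that the variance is $O([Q]^2)$ for $j=3$ as well. For $j=3,4$ the mean equals $\sum_k\Cov(\langle\xi,e_k\rangle,Q_{1,k}(\xi,\dots,\xi))$, so its norm is $O(\sum_k[Q_{1,k}])$. This proves \eqref{eq:poly} for $j=3$. Applying that case to the gradient bounds the variance for $j=4$.

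The bound on $\|\cK\|_\op$ follows from \eqref{eq:qf}. The entries of $\cK$ form the fourth cumulant tensor $\kappa_4$. For a unit vector $e$ and a symmetric $3$-tensor $A$,
\[
\langle\kappa_4,e\otimes A\rangle=\Cov\Bigl(\langle e,\xi\rangle,\ A(\xi,\xi,\xi)-3\sum_kA(\xi,e_k,e_k)\Bigr).
\]
The gradient of the second argument consists of centered quadratic forms, so this is $O(\|A\|_\HS)$. Hence $\|\kappa_4(e,\cdot,\cdot,\cdot)\|_\HS\lesssim1$, and we sum the squares over a basis.
\end{proof}

A function $f$ on $\R^{M\times N}$ is \emph{invariant} if it depends only on the singular values. Suppose that $f$ is smooth and invariant, and that $Z=\sum_{i\le r}s_iu_iv_i^T$ has distinct positive singular values. Complete $(u_i)$ and $(v_j)$ to orthonormal bases and put $E_{ij}=u_iv_j^T$. Then $\nabla f(Z)=\sum_{i\le r}F_iE_{ii}$. Differentiating $\nabla f(OZO')=O\nabla f(Z)O'$ in the orthogonal matrices $O,O'$ gives the following eigenvectors and eigenvalues of $\nabla^2f(Z)$:
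\begin{equation}\label{eq:hess}
\frac{E_{ij}\pm E_{ji}}{\sqrt2}:\quad h^\pm_{ij}=\frac{F_i\mp F_j}{s_i\mp s_j}\quad(i<j\le r);\qquad
E_{ik}\text{ or }E_{ki}:\quad\frac{F_i}{s_i}\quad(i\le r<k).
\end{equation}
Their orthogonal complement is spanned by the $E_{ii}$, and we write $F_{ij}=\nabla^2f(Z)[E_{ii},E_{jj}]$.

The Ornstein--Uhlenbeck smoothing $P_\tau g(Z)=\E g(\sqrt{1-\tau}\,Z+\sqrt\tau X^w)$ preserves invariance. Gaussian integration by parts and Bessel's inequality give, for $|g|\le1$,
\begin{equation}\label{eq:smooth}
|\nabla P_\tau g|\le\tau^{-1/2},\qquad\|\nabla^2P_\tau g\|_\HS\le\sqrt2\,\tau^{-1}.
\end{equation}

\subsection{Rigidity and its consequences.}

Let $Z=(\xi_1,\dots,\xi_N)$ have i.i.d.\ regular columns. Put $x_a=\xi_a/\sqrt N$ and $n_0=\lceil(1-\omega/4)N\rceil$. For $n_0-2\le n\le N$ define
\[
H_n=\sum_{a\le n}x_ax_a^T,\qquad G_n(z)=(H_n-z)^{-1}.
\]
Superscripts $(a)$ and $(ab)$ indicate deleted columns. The MP law $\rho_n$ associated with $H_n$ has Stieltjes transform $m=m_n(z)$. For $\Im z>0$ this is the unique solution with $\Im m>0$ of
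\begin{equation}\label{eq:mp}
z=-\frac1m+\frac{n/N}{1+ym}.
\end{equation}
The measure $\rho_n$ has a density with square root edges on $[\lambda_-,\lambda_+]$, where $\lambda_\pm=(\sqrt{n/N}\pm\sqrt y)^2\asymp1$, and an atom at $0$ if $y>1$. Taking imaginary parts in \eqref{eq:mp} gives $|1+ym|\gtrsim|m|$, and hence $|1+ym|\gtrsim1$. We drop the index when $n=N$.

\begin{theorem}[Spectral rigidity]\label{thm:rigid}
Define $\gamma_i$ by $M\rho_n([\gamma_i,\infty))=i-1/2$. Uniformly in $n$ and in $1\le i\le M\wedge n$,
\[
|\lambda_i(H_n)-\gamma_i|\prec N^{-2/3}\min(i,\,M\wedge n+1-i)^{-1/3}.
\]
\end{theorem}

This is the identity covariance case of~\cite[Corollary~2.7]{FMPW}, whose hypothesis on the columns is \eqref{eq:qf}; see also~\cite{PY,BX}. It implies that the eigenvalue counting function differs from that of $M\rho_n$ by $O_\prec(1)$. On an overwhelming event the difference vanishes outside the $N^{-1/2}$-neighborhood $\mathcal I$ of $[\lambda_-,\lambda_+]$. Thus, simultaneously for all $C^1$ functions $\phi$,
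\begin{equation}\label{eq:count}
\Tr\phi(H_n)-M\int\phi\,\dd\rho_n\prec\int_{\mathcal I}|\phi'|;\qquad\text{in particular}\quad
\Tr G_n(z)-Mm_n(z)\prec\frac1{|\Im z|}.
\end{equation}

\begin{lemma}\label{lem:iso}
\begin{enumerate}
\item[(i)] The right singular vectors of $Z$ satisfy $v_i(a)^2\prec1/N$ for $i\le r$ and $a\le N$.
\item[(ii)] Let $|z|\lesssim1$, $|\Im z|\ge1/N$ and $d:=1\wedge\dist(z,\supp\rho_n)\ge N^{-1/10}$. For deterministic unit vectors $u,v$,
\[
|x_a^TG_n^{(a)}x_a-ym_n|+|u^T(G_n-m_n)v|+|u^T(G_n^{(a)}-m_n)v|\prec d^{-C}N^{-1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_a=1+x_a^TG_n^{(a)}x_a$. If $\Re z\in\mathcal I$ and $\Im z=N^{\epsilon-1}$, then \eqref{eq:qf} and \eqref{eq:count} give $d_a=1+ym+O_\prec(N^{-\epsilon/2})$. Hence $(Z^TZ/N-z)^{-1}_{aa}=-1/(zd_a)$ is bounded, and (i) follows by taking $\Re z$ on a grid.

In (ii), the first bound follows from the same two estimates. By the Sherman--Morrison formula, $u^T(G_n-G_n^{(a)})v\prec d^{-2}/N$. Burkholder's inequality over the columns then gives $u^T(G_n-\E G_n)v\prec d^{-2}N^{-1/2}$. Finally, $I+zG_n=\sum_{a\le n}x_ax_a^TG_n^{(a)}/d_a$, so
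\[
u^Tv+z\,\E u^TG_nv=\frac{n/N}{1+ym_n}\,\E u^TG_nv+O_\prec(d^{-C}N^{-1/2}).
\]
By \eqref{eq:mp}, this identifies the mean.
\end{proof}

\subsection{Interpolation matrices and basic estimates.}

Let $(Y_t)_{t\ge0}$ be a Brownian motion in $\R^M$ started at $Y_0=q$, and let $\bg$ be an independent standard Gaussian vector. Define
\begin{equation}\label{eq:interp}
\begin{gathered}
\bar q_t=\E[q\mid Y_t],\qquad J_t=t^{-1}\Cov(q\mid Y_t),\qquad D_t=\E J_t^2-J_t^2,\\
q(t)=\bar q_t+(t\,\E J_t)^{1/2}\bg .
\end{gathered}
\end{equation}
The vector $q(t)$ is isotropic and tends to $q$ in $L^2$ as $t\to0$. Let the columns of $X(t)$ be independent copies of $q(t)$. The next lemma is proved in Appendix~\ref{app:interp}. Apart from the Poincar\'e inequality, it is the only place where log-concavity is used.

\begin{lemma}\label{lem:interp}
There is a universal $c_0\in(0,1/2]$ such that the following hold for $0<t\le1/2$.
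\begin{enumerate}
\item[(i)] For smooth $\phi$ with bounded derivatives, $\frac{\dd}{\dd t}\E\phi(q(t))=\frac12\E\Tr\bigl(D_t\nabla^2\phi(q(t))\bigr)$.
\item[(ii)] We can write $q(t)=\sqrt{1-c_0t}\,\xi+\sqrt{c_0t}\,\bg'$, where $\bg'$ is standard Gaussian and independent of $(\xi,D_t)$. The vector $\xi$ is regular, has a density, and satisfies $|\sqrt{\theta(\xi)}-\sqrt\theta|\lesssim\sqrt t$.
\item[(iii)] We have $\E D_t=0$ and $\|D_t\|_\op\le1$. For every deterministic $A\in\C^{M\times M}$,
\[
\E\Tr|D_t|\lesssim Mt^{1/6},\qquad\E|\Tr AD_t|^2\lesssim Mt^{1/12}\|A\|_\op^2 .
\]
\end{enumerate}
\end{lemma}

\section{Proof of Theorems~\ref{thm:coupling} and~\ref{thm:LR}}\label{sec:main}

\subsection{Reduction to two propositions.}

Fix a small constant $\varepsilon_0>0$, let $\zeta$ be an independent standard Gaussian variable, and set
\[
T=N^{-\varepsilon_0},\qquad\delta=T^{1/24},\qquad\sigma=T^{1/8},\qquad\Upsilon=e^{\sigma\zeta/N}.
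\]
The small random dilation $\Upsilon$ smooths the trace, which may be nearly deterministic.

\begin{proposition}[Comparison]\label{prop:compare}
The total variation distance between the laws of the spectra of $H(\Upsilon X)$ and $H(\Upsilon X(T))$ is $O_\prec(\delta)$.
\end{proposition}

\begin{proposition}[Gaussian-divisible ensemble]\label{prop:div}
If $\varepsilon_0$ is small enough, then \eqref{eq:LR} holds with $H$ replaced by $H(\Upsilon X(T))$. Moreover, $U(\widehat\lambda(W))$ is asymptotically standard normal, and its modulus exceeds $\frac12(\log N)^{2/3}$ with probability $O(N^{-c})$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:LR}]
Multiplying $X$ by $\Upsilon$ leaves $\widehat\lambda$ unchanged and changes $\Tr H$ by $O(\sigma)$ in $L^1$. Now apply the two propositions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling} and Corollary~\ref{cor}]
Choose $c_N=\frac{\theta-2}{2M}+O(N^{-2})$ so that $\varphi(x)=x+c_Nx(x-1-y)$ is a multiple of $x+\frac{\theta-2}{2M}x^2$. Call $\mu$ rigid if $\sum_i(\mu_i-\gamma_i)^2\le N^{-4/5}$. By Theorem~\ref{thm:rigid}, the Wishart spectrum is overwhelmingly rigid, and overwhelmingly the image under $\varphi$ of a rigid configuration. For rigid $\mu$, the quantities $p_1=\sum\mu_i-M$ and $p_2=\sum\mu_i^2-M(1+y)$ are $O(N^{1/10})$, and expanding \eqref{eq:john} gives
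\begin{equation}\label{eq:U}
2U+1=\frac{p_2-2(1+y)p_1}{y}+O\Bigl(\frac{p_1^2+p_2^2}N\Bigr).
\end{equation}
It follows that $U(\varphi(\mu))=U(\mu)+\alpha+O(N^{-1/2})$.

The Wishart eigenvalue density is $p(\mu)\propto\prod_{i<j}|\mu_i-\mu_j|\prod_i\mu_i^{(|M-N|-1)/2}e^{-N\mu_i/2}$. Therefore
\begin{align*}
\log\frac{p(\varphi(\mu))\prod_i\varphi'(\mu_i)}{p(\mu)}
={}&\sum_{i\le j}\log\bigl(1+c_N(\mu_i+\mu_j-1-y)\bigr)-\frac{Nc_N}2\sum_i\mu_i(\mu_i-1-y)\\
&+\frac{|M-N|-1}2\sum_i\log\bigl(1+c_N(\mu_i-1-y)\bigr).
\end{align*}
On rigid configurations, the terms of order at least two in $c_N$ are deterministic up to $O(N^{-1/2})$. Since $r+|M-N|/2=N(1+y)/2$, the first order term is
\[
\text{const}-\tfrac12Nc_N\bigl(p_2-2(1+y)p_1\bigr)+O(N^{-1/2})=\text{const}-\alpha U+O(N^{-1/2}).
\]
Let $\mathcal A$ be the image under $\varphi$ of the rigid configurations, intersected with $\{|U|\le(\log N)^{2/3}\}$. We have shown that on $\mathcal A$ the density of $\varphi(\mu)$, with $\mu$ restricted to be rigid, is $C_N(1+O(N^{-1/2}))\,\ell p$ for a constant $C_N$. This density gives $\mathcal A$ mass $1-O(N^{-c})$ by Proposition~\ref{prop:div}. So does $\ell p$, by Theorem~\ref{thm:LR} with $g=1$ and the bound $\ell\le N^{o(1)}$. Hence $C_N=1+O(N^{-c})$.

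By Theorem~\ref{thm:LR}, the normalized vector $\varphi(\mu)$ and $\widehat\lambda(H)$ are thus $O(N^{-c})$-close in total variation. A maximal coupling of these vectors, extended to the matrices by conditional sampling, gives \eqref{eq:coupling}. Both traces in $\varrho$ equal $M+O_\Prob(1)$.

The displayed bounds of Corollary~\ref{cor} follow from \eqref{eq:coupling}. Under the Wishart law, $\ell$ has mean $1+o(1)$, and along subsequences it converges to a positive variable of mean one. Le Cam's first lemma gives mutual contiguity.
\end{proof}

\subsection{Analysis of the difference terms.}

Fix $t\le T$. By Lemma~\ref{lem:interp}, $X(t)=\sqrt{1-c_0t}\,Z+\sqrt{c_0t}\,X^w$, where the pairs $(\xi_a,D_a)$ are independent copies of $(\xi,D_t)$. In the rest of this section $\lambda_i,u_i,v_i$ refer to $Z$, so that $\langle x_a,u_i\rangle=\sqrt{\lambda_i}\,v_i(a)$.

Let $\cT$ be a real $4$-tensor on $\R^M$ which is a function of $(\xi_a,D_a)_{a\le n_0}$ and has polynomially bounded moments. A \emph{contraction} of $\cT$ is obtained by choosing zero, one or two disjoint pairs of slots and contracting the $j$th pair against $G_{n_0}(w_j)$. We say that $\cT$ \emph{has size} $\Theta\ge1$ if, for every fixed $c>0$, all its contractions are $O_2(\Theta)$, uniformly for
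\begin{equation}\label{eq:far}
|w_j|\le1/c,\qquad\dist(w_j,\supp\rho_{n_0})\ge c,\qquad|\Im w_j|\ge1/N .
\end{equation}
This condition involves only bounded resolvents. The next proposition, proved in Section~\ref{sec:eth}, turns it into a bound on individual eigenvectors of $H_N$.

\begin{proposition}[Tensors on eigenvectors]\label{prop:eth}
If $\cT$ has size $\Theta$, then
\[
\E\sum_{i,j\le r}\bigl[\cT(u_i,u_j,u_i,u_j)^2+\cT(u_j,u_j,u_i,u_i)^2\bigr]\prec\frac{\Theta^2}{N^2}.
\]
\end{proposition}

Let $\cG\subset\{1,\dots,n_0\}$ have $\lfloor N/2\rfloor$ or $\lceil N/2\rceil$ elements. Put $S=\sum_{a\in\cG}x_ax_a^T$ and $\beta=\E x_a^TD_ax_a=O(1)$. Using subscripts to indicate the slots in which a matrix acts, define
\begin{equation}\label{eq:T}
\cT=\sum_{a\in\cG}(x_ax_a^T)_{12}(D_a)_{34}
-\frac\beta{y^2|\cG|}\Bigl[S_{13}S_{24}+S_{14}S_{23}+S_{12}\Bigl(S-\frac{|\cG|}NI\Bigr)_{34}\Bigr].
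\end{equation}
The following lemma is proved in Appendix~\ref{app:size}.

\begin{lemma}\label{lem:size}
The tensor \eqref{eq:T} has size $\delta N$. The tensors $N^{-1}I_{12}A_{34}$, with $A=\sum_{a\in\cG}D_a$ or $A=\sum_{a\in\cG}(\Tr D_a)x_ax_a^T$, have size $N$.
\end{lemma}

Let $\cD$ be the operator on $\R^{M\times N}$ that applies $D_a$ to the $a$th column. For $i,j\le r$ put
\[
\Gamma_{ij}=\sum_av_i(a)v_j(a)\,u_i^TD_au_j,\qquad\Pi_{ij}=\sum_av_j(a)^2\,u_i^TD_au_i,
\]
\[
\nu_i=\sum_au_i^TD_au_i-\sum_{j\le r}\Pi_{ij}\quad(M<N),\qquad
\nu_i=\sum_av_i(a)^2\Tr D_a-\sum_{j\le r}\Pi_{ji}\quad(M>N).
\]
By \eqref{eq:hess}, every smooth invariant $f$ satisfies
\begin{equation}\label{eq:three}
\Tr(\cD\nabla^2f(Z))=\sum_{i,j}F_{ij}\Gamma_{ij}
+\sum_{i<j}\sum_\pm h_{ij}^\pm\Bigl(\frac{\Pi_{ij}+\Pi_{ji}}2\pm\Gamma_{ij}\Bigr)+\sum_i\frac{F_i}{s_i}\nu_i .
\end{equation}

\begin{lemma}\label{lem:entries}
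There are matrices $\Gamma',\Pi'=O_2(\delta)$ such that
\[
\Gamma_{ij}=\frac{\beta\sqrt{\lambda_i\lambda_j}}{y^2N}+\Gamma'_{ij},\qquad\Pi_{ij}=\Pi'_{ij}+O_\prec(N^{-1}).
\]
Moreover $(\nu_i)_{i\le r}=O_2(\sqrt N)$.
\end{lemma}

\begin{proof}
Split each sum over $a$ in two halves. By exchangeability it suffices to treat the contributions $\Gamma^\cG,\Pi^\cG$ of a set $\cG$ as above. Write $\mathsf s_{ij}=u_i^TSu_j$. Then
\begin{align*}
\sqrt{\lambda_i\lambda_j}\,\Gamma^\cG_{ij}&=\cT(u_i,u_j,u_i,u_j)+\frac\beta{y^2|\cG|}\Bigl[\mathsf s_{ii}\mathsf s_{jj}+2\mathsf s_{ij}^2-\frac{|\cG|}N\mathbf 1_{i=j}\,\mathsf s_{ii}\Bigr],\\
\lambda_j\Pi^\cG_{ij}&=\cT(u_j,u_j,u_i,u_i)+O_\prec(N^{-1}).
\end{align*}
The $\cT$-terms are $O_2(\delta)$ by Proposition~\ref{prop:eth} and Lemma~\ref{lem:size}, and $\lambda_i\asymp1$ overwhelmingly. Since $\|S\|_\op\prec1$, the last two terms in the bracket contribute $O_2(N^{-1/2})$. Next, $\mathsf s_{ii}=\lambda_i\sum_{a\in\cG}v_i(a)^2$. By exchangeability we may regard $\cG$ as a uniformly random subset of its cardinality, so
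\[
\E\Bigl(\sum_{a\in\cG}v_i(a)^2-\frac{|\cG|}N\Bigr)^2\le\E\sum_av_i(a)^4\prec\frac1N
\]
by Lemma~\ref{lem:iso}(i). Replacing $\mathsf s_{ii}\mathsf s_{jj}$ by $\lambda_i\lambda_j|\cG|^2/N^2$ therefore costs $O_2(N^{-1/2})$. Adding the two halves proves the first two claims.

For either matrix $A$ in Lemma~\ref{lem:size}, Proposition~\ref{prop:eth} gives $\E\sum_i(u_i^TAu_i)^2\prec N$. The vectors of row sums and column sums of $\Pi$ have norm at most $\sqrt r\,\|\Pi\|_\HS=O_2(\sqrt N)$. This proves the last claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}.}

It suffices to test against a smooth compactly supported invariant $g$ with $|g|\le1$. Let $\tilde g(\cdot)=\E g(\Upsilon\,\cdot)$ and $f=P_{c_0t}\tilde g$. Applying Lemma~\ref{lem:interp}(i) to each column gives
\begin{equation}\label{eq:deriv}
\frac{\dd}{\dd t}\E\tilde g(X(t))=\frac{\E\Tr(\cD\nabla^2f(Z))}{2(1-c_0t)}.
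\end{equation}
Since $\E\|\cD\|_\HS^2\lesssim N^2t^{1/6}$, the bound \eqref{eq:smooth} shows that the integral of \eqref{eq:deriv} over $[0,N^{-24}]$ is $O(N^{-1})$. For $N^{-24}\le t\le T$ we estimate the three sums in \eqref{eq:three} by Lemma~\ref{lem:entries}.

The first sum equals $\beta(yN)^{-2}\nabla^2f(Z)[Z,Z]+O_2(\delta/t)$. To bound the main term, write
\[
f(e^uZ)=\E\,g\Bigl(e^{u+\sigma\zeta/N}\bigl(\sqrt{1-c_0t}\,Z+e^{-u}\sqrt{c_0t}\,X^w\bigr)\Bigr),
\]
where the expectation is over $\zeta$ and $X^w$. The parameter $u$ shifts $\zeta$ by $uN/\sigma$ and rescales $X^w$. Differentiating the two Gaussian densities gives $|\partial_u^kf(e^uZ)|\lesssim(N/\sigma+\sqrt{MN})^k$ at $u=0$, for $k=1,2$. The main term is therefore $O(\sigma^{-2})$.

In the second sum, call $(i,j)$ close if $|\lambda_i-\lambda_j|\le T^{1/3}$. By rigidity there are $O_\prec(T^{1/3}N^2)$ close pairs. Restricted to them, $\Gamma$ and $\Pi$ are $O_2(\delta+T^{1/6})=O_2(\delta)$, so these pairs contribute $O_2(\delta/t)$. For the other pairs $|s_i\pm s_j|\gtrsim\sqrt N\,T^{1/3}$, and hence $\sum(h^\pm_{ij})^2\lesssim T^{-2/3}|\nabla f|^2$. As $\Gamma,\Pi=O_2(1)$, they contribute $O_2(T^{-1/3}t^{-1/2})$.

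The third sum is $O_2(t^{-1/2})$, because $s_i\asymp\sqrt N$. Altogether
\[
|\E\tilde g(X(T))-\E\tilde g(X)|\prec\frac1N+\int_{N^{-24}}^T\Bigl(\frac1{\sigma^2}+\frac\delta t+\frac{T^{-1/3}}{\sqrt t}\Bigr)\dd t\prec\delta .
\]
This proves Proposition~\ref{prop:compare}.\qed

\section{Proof of Proposition~\ref{prop:eth}}\label{sec:eth}

\subsection{Characteristics and spectral domains.}

Let $\pi$ be a partition of the eight slots of $\cT\otimes\cT$ into four numbered pairs. For complex symmetric $A_1,\dots,A_4$, let $\langle A_1,\dots,A_4\rangle_\pi$ be the number obtained by contracting the $l$th pair against $A_l$.

Fix a small $\epsilon>0$. For a constant $B\ge1$ and $n_0\le n\le N$, let $\bD_n(B)$ be the set of $z\in\C\setminus\R$ for which $m=m_n(z)$ and $\eta=|\Im z|$ satisfy
\begin{equation}\label{eq:domain}
\frac1B\le|m|\le B,\qquad N\eta\,|\Im m|^2\ge\frac{N^\epsilon}B,\qquad
\frac\eta{|\Im m|}+\frac{y(n-n_0)}{N|1+ym|^2}\ge\frac1B .
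\end{equation}
In this section constants may depend on $B$. Note that $N\eta\gtrsim N^\epsilon$ on $\bD_n(B)$. Our goal is to bound
\[
\Lambda(B):=\max_{n,\pi}\ \sup_{z_1,\dots,z_4\in\bD_n(B)}\bigl|\E\langle G_n(z_1),\dots,G_n(z_4)\rangle_\pi\bigr| .
\]
We use three properties of the domains.

\begin{enumerate}
\item[(D1)] If $n>n_0$ and $z\in\bD_n(B)$, then $z':=z-\frac1{N(1+ym)}$ lies in $\bD_{n-1}(B)$, and
\[
m_{n-1}(z')=m_n(z),\qquad|\Im z'|=\eta+\frac{y|\Im m|}{N|1+ym|^2}.
\]
\item[(D2)] There is a constant $B'=B'(B)$ such that $\Re w\pm\ii v\in\bD_n(B')$ whenever $z\in\bD_n(B)$, $|w-z|\le\frac34\eta$ and $|\Im w|\le v\le1\vee|\Im w|$.
\item[(D3)] All points of $\bD_{n_0}(B)$ satisfy \eqref{eq:far} for some $c=c(B)>0$.
\end{enumerate}

The identities in (D1) follow from \eqref{eq:mp}. They show that the first and third conditions in \eqref{eq:domain} are preserved and that the second improves. Up to a change of $B$, the first condition says that $z$ is bounded, and bounded away from $0$ if $y>1$. For such $z$, let $\kappa$ be the distance from $\Re z$ to $\{\lambda_-,\lambda_+\}$. We have the standard estimates
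\begin{equation}\label{eq:imm}
|\Im m|\asymp\sqrt{\kappa+\eta}\quad\text{if }\Re z\in[\lambda_-,\lambda_+],\qquad
|\Im m|\asymp\frac\eta{\sqrt{\kappa+\eta}}\quad\text{otherwise}.
\end{equation}
Thus $|\Im m|$ and $\eta/|\Im m|$ increase with $\eta$ up to constants, and change by bounded factors on the discs in (D2). Also $|1+ym|\asymp1$. This gives (D2). For $n=n_0$ the third condition reads $|\Im m|\le B\eta$, and (D3) follows from \eqref{eq:imm}.

\subsection{Removing one column.}

\begin{lemma}\label{lem:step}
Let $n>n_0$, $z_1,\dots,z_4\in\bD_n(B)$ and $\eta=\min_l|\Im z_l|$. Then
\[
\bigl|\E\langle G_n(z_1),\dots,G_n(z_4)\rangle_\pi-\E\langle G_{n-1}(z_1'),\dots,G_{n-1}(z_4')\rangle_\pi\bigr|
\prec(N\eta)^{-3/2}\bigl(\Lambda(B')+1\bigr).
\]
\end{lemma}

\begin{proof}
Write $G=G_{n-1}$, $x=x_n=\xi/\sqrt N$ and $\Lambda'=\Lambda(B')+1$. The vector $\xi$ is independent of $(G,\cT)$. Let $\mathcal U$ be the union of the closed discs of radius $\eta/2$ about the $z_l$ and their conjugates. Since $|z_l-z_l'|\lesssim1/N\ll\eta$, property (D2) at $z'_l$ applies to all $w\in\mathcal U$. Let $\cR(a)$ be the class of matrices $\int G(w)\,\mathfrak m(\dd w)$, where $\mathfrak m$ is a deterministic complex measure on $\mathcal U$ of total variation $O(a)$. Then
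\begin{equation}\label{eq:R}
\begin{gathered}
N^{-1}G(z_k)G(z_l)\in\cR((N\eta)^{-1}),\qquad G(z_l)-G(z_l')\in\cR((N\eta)^{-1}),\\
G(z_l)-G(z'_l)-(z_l-z_l')G(z_l)^2\in\cR((N\eta)^{-2}).
\end{gathered}
\end{equation}
The first claim follows from the resolvent identity if $|z_k-z_l|\ge\eta/4$. In all other cases use Cauchy's formula on $|w-z_l|=\eta/2$.

\smallskip\noindent\emph{Step 1: a norm bound.}
Contract some disjoint pairs of slots of $\cT$ against matrices in $\cR(a_1),\cR(a_2),\dots$. Compose each remaining slot $s$ with a function $A_s$ of $H_{n-1}$ such that $A_sA_s^*\le c_s|G(w_s)|$ for a deterministic $w_s\in\mathcal U$. We claim that the resulting tensor $Q$ satisfies
\begin{equation}\label{eq:normbound}
\E\|Q\|_\HS^2\prec\prod_ja_j^2\prod_sc_s\cdot\Lambda' .
\end{equation}
Indeed, $\|Q\|^2_\HS$ is a bracket $\langle\cdots\rangle_{\pi'}$ in which each open slot is joined to its copy through $A_sA_s^*$. It is monotone in each of these positive matrices. On the overwhelming event $\|H_{n-1}\|_\op\lesssim1$,
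\begin{equation}\label{eq:abs}
|G(w)|\lesssim\sum_v\Im G(\Re w+\ii v),
\end{equation}
where $v=2^k|\Im w|$, $k\ge0$, runs over the $O(\log N)$ values up to $1\vee|\Im w|$. By (D2), all resolvents that now occur have parameters in $\bD_{n-1}(B')$. This proves \eqref{eq:normbound}. From \eqref{eq:abs} and \eqref{eq:count} we also get $\Tr|G(w)|\prec N$.

\smallskip\noindent\emph{Step 2: brackets containing $x$.}
Consider a bracket in which $j\ge1$ arguments have the form $G(z_l)xx^TG(z_l)$, and the others are resolvents $G(w)$ with $w\in\mathcal U$. We claim that
\begin{equation}\label{eq:xbracket}
\E|\langle\cdots\rangle_\pi|\prec
\begin{cases}(N\eta)^{-1}\Lambda',&j=1,\\(N\eta)^{-3/2}\Lambda',&j\ge2.\end{cases}
\end{equation}
Whenever an argument $G(w)$ joins the two copies of $\cT$, write it as $G(w)^{1/2}G(w)^{1/2}$ and give one factor to each copy. By Cauchy--Schwarz over these indices, the bracket is at most $\|Q^1(\xi,\dots,\xi)\|\,\|Q^2(\xi,\dots,\xi)\|$ in modulus. Here $Q^1,Q^2$ are Hilbert space valued multilinear maps, independent of $\xi$, of degrees $j_1+j_2=2j$. Each of their arguments enters $\cT$ through a matrix $N^{-1/2}G(z_l)$.

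Let $Q$ be one of them, of degree $p\le4$. In $[Q]$, a traced pair is contracted against $N^{-1}G(z_k)G(z_l)\in\cR((N\eta)^{-1})$. An untraced slot has $A_sA_s^*\le(N\eta)^{-1}|G(z_l)|$. Hence \eqref{eq:normbound} gives $\E[Q]^2\prec(N\eta)^{-p}\Lambda'$. For $p\ge3$ we also need the last term of \eqref{eq:poly}. Take for $(e_k)$ an eigenbasis of $H_{n-1}$, and let $g_k$ be the eigenvalues of the resolvent in slot $s$. Then $Q_{s,k}=N^{-1/2}g_k\widetilde Q_k$, where $\widetilde Q_k$ has $e_k$ inserted directly in $\cT$. Therefore
\[
\E\Bigl(\sum_k[Q_{s,k}]\Bigr)^2\le\E\Bigl[\frac1N\sum_k|g_k|\cdot\sum_k|g_k|\,[\widetilde Q_k]^2\Bigr]\prec(N\eta)^{-(p-1)}\Lambda' .
\]
We used $\Tr|G|\prec N$ and \eqref{eq:normbound} with $A_s=|G(z_l)|^{1/2}$. Lemma~\ref{lem:poly} now yields
\[
\|Q(\xi,\dots,\xi)\|_2\prec(N\eta)^{-e(p)}\sqrt{\Lambda'},\qquad e(0),\dots,e(4)=0,\ \tfrac12,\ 1,\ 1,\ \tfrac32 .
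\]
The sum $e(j_1)+e(j_2)$ equals $1$ if $j_1+j_2=2$, and is at least $3/2$ if $j_1+j_2\ge4$. This proves \eqref{eq:xbracket}.

\smallskip\noindent\emph{Step 3: expansion.}
Put $d_l=1+x^TG(z_l)x$ and $\bar d_l=1+ym_n(z_l)$. By \eqref{eq:qf}, \eqref{eq:count} and the Ward identity, $d_l^{-1}-\bar d_l^{-1}\prec(N\eta)^{-1/2}$. The Sherman--Morrison formula gives
\[
G_n(z_l)=G(z'_l)+\Delta_l,\qquad\Delta_l=\bigl(G(z_l)-G(z'_l)\bigr)-d_l^{-1}G(z_l)xx^TG(z_l).
\]
Expand the bracket by multilinearity. By \eqref{eq:R} and \eqref{eq:xbracket}, every term with at least two factors $\Delta_l$ has expectation $O_\prec((N\eta)^{-3/2}\Lambda')$. In a term with exactly one such factor, we may replace $d_l$ by $\bar d_l$ at the same cost. We then average over $\xi$. Since $z_l-z_l'=1/(N\bar d_l)$, the factor $\Delta_l$ becomes $G(z_l)-G(z'_l)-(z_l-z'_l)G(z_l)^2$, which lies in $\cR((N\eta)^{-2})$.
\end{proof}

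\subsection{Proof of Proposition~\ref{prop:eth}.}

Start from $z_1,\dots,z_4\in\bD_n(B)$ and apply Lemma~\ref{lem:step} until $n_0$ columns remain. By (D1), $m_l=m_n(z_l)$ stays constant, and $N|\Im z_l|$ increases by at least $c|\Im m_l|$ at each step. Let $\eta_l$ be the initial value of $|\Im z_l|$. The error factors sum to at most
\[
\sum_l\sum_{k\ge0}(N\eta_l+ck|\Im m_l|)^{-3/2}\lesssim\sum_l\Bigl[(N\eta_l)^{-3/2}+\frac{(N\eta_l)^{-1/2}}{|\Im m_l|}\Bigr]\lesssim N^{-\epsilon/2}.
\]
At the last step the resolvents are overwhelmingly bounded, by (D3) and rigidity. The bracket is then at most a constant times the product of the norms of two contractions of $\cT$. Hence
\[
\Lambda(B)\prec\Theta^2+N^{-\epsilon/2}\Lambda(B').
\]
We have $\Lambda(B)\le N^C$ for large $N$, with $C$ independent of $B$. A bounded number of iterations therefore gives $\Lambda(B)\prec\Theta^2$ for every fixed $B$.

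Cover the $N^{-1/2}$-neighborhood of $[\lambda_-,\lambda_+]$ by intervals $I$ with centers $E_I\in[\lambda_-,\lambda_+]$ and half-lengths
\[
\eta_I=\frac{N^{\epsilon-1}}{\kappa_I+N^{-1/2}},\qquad\kappa_I=\dist(E_I,\{\lambda_-,\lambda_+\}).
\]
Each dyadic range of $\kappa_I+N^{-1/2}$ needs $O(1+\kappa_I/\eta_I)$ intervals, so we can arrange that $\sum_I\eta_I^2\lesssim N^{2\epsilon-1}\log N$. By \eqref{eq:imm}, $z_I=E_I+\ii\eta_I$ lies in $\bD_N(B)$ for a fixed $B$. The spectral projection of $H_N$ on $I$ is at most $2\eta_I\Im G_N(z_I)$. Let $\pi_0$ join each slot to its copy. Then
\[
\sum_{\lambda_i\in I,\,\lambda_j\in I'}\cT(u_i,u_j,u_i,u_j)^2
\le16\,\eta_I^2\eta_{I'}^2\bigl\langle\Im G_N(z_I),\Im G_N(z_{I'}),\Im G_N(z_I),\Im G_N(z_{I'})\bigr\rangle_{\pi_0}.
\]
The same bound, with permuted arguments, holds for $\cT(u_j,u_j,u_i,u_i)$. Taking expectations and summing over $I,I'$ gives $O_\prec(N^{4\epsilon-2}\Theta^2)$. Since $\epsilon$ is arbitrary, the proof is complete.\qed

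\section{Proof of Proposition~\ref{prop:div}}\label{sec:div}

Put $\tau=c_0T$, $K=\lceil\tau^{-8}\rceil$ and $R=K^4$. Below, the exponents in $R^C$ are absolute constants, and we choose $\varepsilon_0$ so small that every such $R^C$ is at most $N^{1/4}$.

For $1\le k\le R$, let $w_k$ be the polynomial defined by $w_k(1+y+2\sqrt y\cos\vartheta)=2\cos k\vartheta$, multiplied by a smooth cutoff. The cutoff equals $1$ within distance $R^{-2}$ of $[\lambda_-,\lambda_+]$ and vanishes beyond distance $2R^{-2}$. Then $\|w_k^{(j)}\|_\infty\le C_jR^{2j}$. Define
\[
L_k(Z)=\Tr w_k(H(Z))-M\int w_k\,\dd\rho,\qquad L=(L_1,\dots,L_R).
\]
If $Z$ has i.i.d.\ regular columns, then $L_1=(\Tr H-M)/\sqrt y$ overwhelmingly, and $L_2=2U+1+O_\prec(N^{-1})$ by \eqref{eq:U}.

We shall use the semicircular measure $\varsigma(\dd x)=yx\rho(\dd x)=\frac{2y}\pi\sin^2\vartheta\,\dd\vartheta$, $0\le\vartheta\le\pi$. On its support $w_k'=k\sin k\vartheta/(\sqrt y\sin\vartheta)$. Therefore
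\begin{equation}\label{eq:cheb}
\begin{gathered}
\int w_k'w_l'\,\dd\varsigma=k^2\mathbf 1_{k=l},\qquad\int w_k'\,\dd\varsigma=\sqrt y\,\mathbf 1_{k=1},\qquad\int(x-1-y)w_k'\,\dd\varsigma=2y\,\mathbf 1_{k=2},\\
\mathrm{p.v.}\!\int\frac{w_k'(x')}{x-x'}\,\varsigma(\dd x')=\frac k2w_k(x),\qquad x\in(\lambda_-,\lambda_+).
\end{gathered}
\end{equation}

\subsection{Joint law of the linear statistics.}

\begin{lemma}\label{lem:clt}
There are numbers $a_3,\dots,a_R$, depending only on $M$ and $N$, with the following property. Let $\bN_{\theta'}$ have independent Gaussian coordinates with means $0,\theta'-1,a_3,\dots,a_R$ and variances $\theta',4,6,\dots,2R$. Suppose that the columns of $Z$ are independent copies of a regular $\xi$ with $\theta(\xi)=\theta'$. If the partial derivatives of $\phi:\R^R\to\R$ of orders $1,2,3$ are bounded by $1$, then
\[
|\E\phi(L(Z))-\E\phi(\bN_{\theta'})|\prec R^CN^{-1/2}.
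\]
\end{lemma}

\begin{proof}
Let $h$ satisfy the same bounds as $\phi$. Put $F=h(L(Z))$ and $\cL=\Delta-Z\cdot\nabla$. We compute $\E\cL F$ in two ways, and write $\approx$ for equality up to $O_\prec(R^CN^{-1/2})$.

\smallskip\noindent\emph{First computation.}
Let $w'[\cdot,\cdot]$ be the divided difference of $w'$. Summing over all $M$ eigenvalues, second order perturbation theory gives
\[
\cL\Tr w(H)=\sum_i2(1-\lambda_i)w'(\lambda_i)+\frac1N\sum_{i,j}(\lambda_i+\lambda_j)w'[\lambda_i,\lambda_j]+\frac2N\sum_i\lambda_iw''(\lambda_i).
\]
Linearize this around $M\rho$ using \eqref{eq:count}. Up to a constant depending only on $w,M,N$, and an error $O_\prec(R^C/N)$, we obtain the centered linear statistic of
\[
\mathcal Aw(x)=2(1-x)w'(x)+2y\int(x+x')w'[x,x']\,\rho(\dd x').
\]
Write $\frac{x+x'}{x-x'}=1+\frac{2x'}{x-x'}$. By the last identity in \eqref{eq:cheb} with $k=1$, the coefficient of $w'(x)$ is $2(1-x)+2y+2(x-1-y)=0$. The same identity then gives $\mathcal Aw_k=\text{const}-2kw_k$ on $[\lambda_-,\lambda_+]$. This extends to the set where the cutoff equals $1$, since both sides are polynomials there. Also $\nabla L_k\cdot\nabla L_l=\frac4N\Tr\bigl(Hw_k'(H)w_l'(H)\bigr)\approx4k^2\mathbf 1_{k=l}$. Hence, for constants $a_k$ depending only on $M,N$,
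\begin{equation}\label{eq:first}
\cL L_k\approx-2k(L_k-a_k),\qquad\E\cL F\approx\E\sum_k\bigl[4k^2\partial_k^2h-2k(L_k-a_k)\partial_kh\bigr].
\end{equation}
For Gaussian $Z$ we have $\E\cL L_k=0$, $\E\Tr W=M$ and $\E\Tr W^2=M(1+y)+y$. Thus $a_1\approx0$ and $a_2\approx1$.

\smallskip\noindent\emph{Second computation.}
We have $\E\cL F=N\E\cL_NF$, where $\cL_N$ acts on the last column $\xi=\sqrt N x$. Put
\[
G=G_{N-1},\qquad d(z)=1+N^{-1}\Tr G(z),\qquad Q(z)=x^TG(z)x-N^{-1}\Tr G(z).
\]
Let $\widetilde{w_k'}$ be a compactly supported almost analytic extension of $w_k'$ of large fixed order, and set $\{\psi\}_k=\pi^{-1}\int_\C\bar\partial\widetilde{w_k'}\,\psi$. If $\psi$ is the Stieltjes transform of a measure, then $\{\psi\}_k$ is the integral of $w_k'$ against it. Since $\Tr G_N-\Tr G=-\partial_z\log(d+Q)$, the Helffer--Sj\"ostrand formula gives
\[
\Tr w_k(H_N)=\Tr w_k(H_{N-1})+\{\log(d+Q)\}_k .
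\]
Given the other columns, $F$ is therefore a functional $\Psi(Q)$. For $0\le s\le1$ we have $|\Im(z(d+sQ))|\ge|\Im z|$, so $|d+sQ|^{-1}\le|z|/|\Im z|$. Negative powers of $|\Im z|$ are absorbed by $\bar\partial\widetilde{w_k'}$ at the price of a factor $R^C$. By \eqref{eq:qf}, $Q(z)\prec N^{-1/2}/|\Im z|$. Moreover
\[
\cL_NQ=-2Q,\qquad\nabla_\xi Q(z)\cdot\nabla_\xi Q(z')=4N^{-2}\xi^TG(z)G(z')\xi .
\]
The chain rule gives $\cL_NF=-2\Psi'(Q)[Q]+\Psi''(Q)[\nabla_\xi Q(z)\cdot\nabla_\xi Q(z')]$, where $\Psi''$ acts on functions of two variables. Expanding at $Q=0$ and using $\E_\xi Q=0$, we get
\begin{equation}\label{eq:col}
\E\cL F\approx-\frac2N\,\E\,\Psi''(0)\bigl[\Tr\bigl(G(z')\cK G(z)\bigr)\bigr],
\end{equation}
with $\cK$ as in Lemma~\ref{lem:poly}.

We now replace $G$ by $mI$. For deterministic $A$, the Poincar\'e inequality gives $\Var\Tr AG\lesssim N^{-1}|\Im z|^{-4}\|A\|_\HS^2$. Also $\|\E G-mI\|_\HS\prec|\Im z|^{-C}$; this follows from Lemma~\ref{lem:iso}(ii) if $|\Im z|\ge N^{-1/10}$, and is trivial otherwise. By Lemma~\ref{lem:poly},
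\[
\E\|\cK(G-mI)\|_\HS^2\lesssim\|\cK\|_\op^2\|\E G-mI\|_\HS^2+\frac{\|\cK\|_\HS^2}{N|\Im z|^4}\prec|\Im z|^{-C}.
\]
Since $\|G\|_\HS+\|mI\|_\HS\lesssim\sqrt N/|\Im z|$, we may replace the trace in \eqref{eq:col} by $m(z)m(z')\Tr(\cK I)=(\theta'-2)M\,m(z)m(z')$. We may also replace $d$ by $1+ym$ and evaluate the derivatives of $h$ at $L$. With $b=ym/(1+ym)$, this yields
\[
\E\cL F\approx-\frac{2(\theta'-2)}y\,\E\Bigl[\sum_{k,l}\{b\}_k\{b\}_l\,\partial_k\partial_lh-\sum_k\{b^2\}_k\,\partial_kh\Bigr].
\]
By \eqref{eq:mp}, $b=y(1+zm)$ and $b^2=-(z-1-y)b-y$. So $b$ and $b^2$ are the Stieltjes transforms of $\varsigma$ and $-(x-1-y)\varsigma$. From \eqref{eq:cheb} we conclude that
\begin{equation}\label{eq:second}
\E\cL F\approx-2(\theta'-2)\,\E[\partial_1^2h+2\partial_2h].
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Together, \eqref{eq:first} and \eqref{eq:second} say that $\E(\mathcal Oh)(L)\approx0$. Here $\mathcal O$ generates the Ornstein--Uhlenbeck process on $\R^R$ with rates $2k$ and stationary law $\bN_{\theta'}$. The function $h=-\int_0^\infty(e^{s\mathcal O}\phi-\E\phi(\bN_{\theta'}))\,\dd s$ solves $\mathcal Oh=\phi-\E\phi(\bN_{\theta'})$. By Mehler's formula it satisfies the required derivative bounds, also when $\theta'=0$.
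\end{proof}

\subsection{Smoothed functions depend on few statistics.}

Let $\Omega$ be the convex set of ordered $\lambda\in\R^r$ with $\sum_i(\lambda_i-\gamma_i)^2\le(N\tau)^{-1}$. If $Z$ has i.i.d.\ regular columns, the spectra of $H(Z)$ and $H(\Upsilon Z)$ lie overwhelmingly in $\Omega$, by Theorem~\ref{thm:rigid}.

\begin{lemma}\label{lem:few}
Let $g$ be invariant with $|g|\le1$, and let $f=P_\tau g$. There is a function $\Phi:\R^R\to[-1,1]$, with partial derivatives of order at most $3$ bounded by $R^C$, such that $|f(Z)-\Phi(L(Z))|\lesssim\sqrt\tau$ whenever the spectrum of $H(Z)$ lies in $\Omega$.
\end{lemma}

\begin{proof}
Regard $f$ and $L$ as functions of the spectrum, and let $\lambda,\lambda'\in\Omega$ have distinct entries. By the mean value theorem, $f(\lambda)-f(\lambda')=\langle\psi,\sqrt N(\lambda-\lambda')\rangle$, where $\psi_i=F_i/(2\sqrt{\lambda_i''})$ is evaluated at an intermediate point $\lambda''\in\Omega$. Note that $\sqrt N|\lambda-\lambda'|\le2\tau^{-1/2}$.

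Cut $[\lambda_-,\lambda_+]$ into $K$ equal intervals, and group the indices into blocks according to the position of $\gamma_i$. Each block $I$ has $|I|\gtrsim NK^{-3/2}$, and $(s_i-s_j)^2\lesssim NK^{-2}$ for $i,j\in I$. Let $\bar F_I$ be the average of $F_i$ over $I$. By \eqref{eq:hess} and \eqref{eq:smooth},
\[
\sum_I\sum_{i\in I}(F_i-\bar F_I)^2=\sum_I\frac1{|I|}\sum_{i<j\in I}(h^+_{ij})^2(s_i-s_j)^2\lesssim K^{-1/2}\tau^{-2}\le\tau^2 .
\]
The factor $1/\sqrt{\lambda''_i}$ varies by $O(1/K)$ in a block. So $\psi$ is within $O(\tau)$ of a vector $(N^{-1/2}\chi(\gamma_i))_i$, where $\chi$ is a step function with $K$ steps and $|\chi|\lesssim K^{3/4}/\tau$. Replace each jump of $\chi$ by a linear piece of length $K^{-3}$. Then approximate the result by a polynomial $p$ of degree less than $R=K^4$, using Jackson's theorem. Each operation changes the vector by $O(K^{-1/4}/\tau)=O(\tau)$. Thus
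\[
f(\lambda)-f(\lambda')=\sum_ip(\gamma_i)(\lambda_i-\lambda'_i)+O(\sqrt\tau).
\]
Near $[\lambda_-,\lambda_+]$, a primitive of $p$ has the form $\sum_{k\le R}c_kw_k$ with $|c_k|\lesssim R$. By Taylor's formula the last sum is $\sum_kc_k(L_k(\lambda)-L_k(\lambda'))+O(R^C/N)$. Hence, by continuity, for all $\lambda,\lambda'\in\Omega$,
\[
|f(\lambda)-f(\lambda')|\le C\sqrt\tau+CR^2|L(\lambda)-L(\lambda')| .
\]
The function $l\mapsto\inf_{\lambda'\in\Omega}\{f(\lambda')+CR^2|l-L(\lambda')|\}$ is $CR^2$-Lipschitz, and at $l=L(\lambda)$ it is within $C\sqrt\tau$ of $f(\lambda)$. Truncate it to $[-1,1]$ and mollify it at scale $R^{-4}$ in each coordinate.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:div}.}

The assertions about $U$ follow from Lemma~\ref{lem:clt} with $\theta'=2$. Regard the function in \eqref{eq:LR} as an invariant function $g$ of the data matrix, and let $f,\Phi$ be as in Lemma~\ref{lem:few}. Write $X(T)=\sqrt{1-\tau}\,Z+\sqrt\tau X^w$, and let $\theta'=\theta(\xi)$.

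Given $\Upsilon$, the laws of $\Upsilon X^w$ and $X^w$ are $O(N|\log\Upsilon|)$-close in total variation. Hence $\E g(\Upsilon X(T))=\E f(\Upsilon Z)+O(\sigma)$. By \eqref{eq:count} and \eqref{eq:cheb},
\[
L_k(\Upsilon Z)=L_k(Z)+2\sqrt y\,\sigma\zeta\,\mathbf 1_{k=1}+O_\prec(R^C/N).
\]
Let $\bN'$ be $\bN_{\theta'}$ with its first variance increased to $v=\theta'+4y\sigma^2$. Lemmas~\ref{lem:clt} and~\ref{lem:few} give
\begin{equation}\label{eq:gauss}
\E g(\Upsilon X(T))=\E\Phi(\bN')+O(\sigma).
\end{equation}

The density of $\bN'$ with respect to $\bN_2$ is $\ell_1(l_1)\ell_2(l_2)$. Here $\ell_1$ is the density of $N(0,v)$ with respect to $N(0,2)$, and
\[
\ell_2(2u+1)=e^{\alpha'u-\alpha'^2/2},\qquad\alpha'=(\theta'-2)/2 .
\]
Multiply $\ell_1$ by a smooth cutoff equal to $1$ for $|l_1|\le\sqrt{\log(1/\sigma)}$, and $\ell_2$ by one equal to $1$ for $|u|\le(\log N)^{2/3}$. Let both cutoffs vanish one unit further out, and call the product $\tilde\ell$. Since $\sigma^2\lesssim v\lesssim1$, the truncation removes $\bN'$-mass $O(\sigma^c)$. Also $|\tilde\ell|+|\nabla\tilde\ell|\prec\sigma^{-3}$, and the derivatives of order at most $3$ are bounded by $R^C$. Apply the two lemmas to $X^w$ and recall that $\sqrt\tau\le\sigma^4$. We obtain
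\[
\E\Phi(\bN')=\E(\tilde\ell\,\Phi)(\bN_2)+O(\sigma^c)=\E\bigl[\tilde\ell(L)\,P_\tau g\bigr](X^w)+O_\prec(\sigma^c).
\]
The operator $P_\tau$ is symmetric for the Gaussian measure. By interpolating along a rotation of two independent Gaussian matrices, we have $\E|P_\tau F-F|(X^w)\lesssim\sqrt\tau\,\E|\nabla F|(X^w)$. Since $|\nabla L_1|+|\nabla L_2|\prec1$, we may replace $P_\tau g$ by $g$ at a cost $O_\prec(\sqrt\tau\sigma^{-3})=O_\prec(\sigma)$.

Finally, replace $L_1$ by $(\Tr W-M)/\sqrt y$ and $L_2$ by $2U+1$. The variable $N\Tr W$ is $\chi^2_{MN}$ and is independent of $\widehat\lambda(W)$. The law of $(\Tr W-M)/\sqrt y$ is $O(1/N)$-close to $N(0,2)$ in total variation. Integrating out the trace, we find that \eqref{eq:gauss} equals
\[
\E\Bigl[e^{\alpha'U-\alpha'^2/2}\,\mathbf 1_{\{|U|\le(\log N)^{2/3}\}}\,g\bigl(\widehat\lambda(W),\sqrt v\,\zeta\bigr)\Bigr]+O(N^{-c}).
\]
The sharp cutoff is allowed by the tail bound on $U$, because the truncated $\ell_2$ is at most $N^{o(1)}$. By Lemma~\ref{lem:interp}(ii), $|\alpha'-\alpha|+|\sqrt v-\sqrt\theta|\lesssim\sigma$. As $g$ is Lipschitz in its last variable, we may replace $\alpha',v$ by $\alpha,\theta$. This proves the proposition.\qed

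\appendix

\section{Proof of Lemma~\ref{lem:interp}}\label{app:interp}

Fix $t$ and drop it from the notation. The vector $Y=Y_t$ has a smooth log-concave density $e^{-V}$, covariance $(1+t)I$ and bounded Poincar\'e constant. Differentiating the Gaussian convolution gives
\[
\bar q=Y-t\nabla V(Y),\qquad J=\nabla_Y\bar q=I-P,\qquad P:=t\nabla^2V(Y),\qquad0\le P\le I .
\]
We use the Brascamp--Lieb inequality~\cite{BL} in two ways. First, if $(\partial_eF)^2\le A\cdot e^T\nabla^2Ve$ for all $e$, where $A$ is a function, then $\Var F(Y)\le\E A(Y)$. Second, given $Y$, the vector $\chi=(q-\bar q)/\sqrt t$ is $1$-strongly log-concave, so it has Poincar\'e constant at most $1$. It is centered, with covariance $J$.

\smallskip\noindent\emph{Proof of (i).}
As $t$ decreases, $\bar q_t$ is a martingale. The reversed process $Y$ has identity diffusion matrix, so $\bar q_t$ has quadratic variation $J_t^2|\dd t|$. In particular $t\,\E J_t=I-\Cov\bar q_t$ has derivative $\E J_t^2$. Now (i) follows from It\^o's formula and Gaussian integration by parts.

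\smallskip\noindent\emph{The mean of $P$.}
We claim that
\begin{equation}\label{eq:fisher}
\E\Tr P=t\,\E|\nabla V(Y)|^2\lesssim Mt^{1/6}.
\end{equation}
The equality is integration by parts. Let $k=\lceil t^{-1/3}\rceil$ and $s=\sqrt{kt/(1+t)}\le1$. Let $\bar Y$ be the average of $k$ further independent copies of $Y$, and put $Y'=(1-s)Y+s\bar Y$. Convexity gives $\E V(Y')\le\E V(Y)$. Also $\E\langle\nabla V(Y),Y'-Y\rangle=-sM$. Since $0\le\nabla^2V\le1/t$,
\[
\tfrac t2|\nabla V(Y')-\nabla V(Y)|^2\le V(Y')-V(Y)-\langle\nabla V(Y),Y'-Y\rangle ,
\]
and the right side has mean at most $sM$.

By~\cite{CFP}, a normalized sum of $k$ independent copies of an isotropic vector in $\R^M$ with Poincar\'e constant $C$ is at squared Wasserstein-$2$ distance at most $CM/k$ from the standard Gaussian. So there is a standard Gaussian $\bg$, independent of $Y$, with $\E|s\bar Y-\sqrt t\,\bg|^2\lesssim tM/k$. Put $Y''=(1-s)Y+\sqrt t\,\bg$ and $\mathcal E=\sqrt t\,(\nabla V(Y'')-\nabla V(Y))$. Then $\E|\mathcal E|^2\lesssim M(s+1/k)\lesssim Mt^{1/3}$. Integrating by parts first in $Y$ and then in $\bg$ gives
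\[
t\,\E\langle\nabla V(Y),\nabla V(Y'')\rangle=(1-s)t\,\E\Delta V(Y'')=(1-s)\E\langle\bg,\mathcal E\rangle .
\]
Hence $t\,\E|\nabla V(Y)|^2=\E\langle(1-s)\bg-\sqrt t\nabla V(Y),\mathcal E\rangle\le2\sqrt M\|\mathcal E\|_2$, which proves \eqref{eq:fisher}.

\smallskip\noindent\emph{The fluctuations of $P$.}
Let $A$ be real symmetric. Given $Y$, the bilinear form $\E\nabla\phi_1\cdot\nabla\phi_2-\Cov(\phi_1,\phi_2)$ on functions of $\chi$ is nonnegative. As in the stability argument of~\cite{CF}, we apply Cauchy--Schwarz for this form to $\phi_1=\langle e,\chi\rangle$ and $\phi_2=\chi^TA\chi$. This gives
\[
\bigl|\E[\langle e,\chi\rangle\chi^TA\chi\mid Y]\bigr|\le2\,(e^TPe)^{1/2}\|A\|_\HS .
\]
The left side equals $\sqrt t\,|\partial_e\Tr AP|$. By the Brascamp--Lieb inequality, every smooth function $\Psi$ of a symmetric matrix therefore satisfies
\begin{equation}\label{eq:poincareP}
\Var\Psi(P)\le4\,\E\|\nabla\Psi(P)\|_\HS^2 .
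\end{equation}

\smallskip\noindent\emph{Proof of (iii).}
We have $D=(2P-P^2)-\E(2P-P^2)$ and $0\le2P-P^2\le I$. Together with \eqref{eq:fisher}, this gives all claims except the last. For that one we may assume that $A$ is real symmetric with $\|A\|_\op\le1$. By \eqref{eq:poincareP}, $\Var\Tr AP^2\le16\,\E\Tr P$. Let $F=\Tr AP-\E\Tr AP$. We showed above that $|\nabla F|\le2\sqrt{M/t}$. The Brascamp--Lieb inequality also gives
\[
\Var\bigl(t\langle\nabla V,A\nabla V\rangle\bigr)\le4t^2\,\E\langle A\nabla V,\nabla^2VA\nabla V\rangle\le4\,\E\Tr P .
\]
Since $\Tr AP=t\operatorname{div}(A\nabla V)$, integration by parts yields
\[
\E F^2=t\,\E\bigl[F\langle\nabla V,A\nabla V\rangle\bigr]-t\,\E\langle\nabla F,A\nabla V\rangle\le2\bigl(\|F\|_2+\sqrt M\bigr)(\E\Tr P)^{1/2}.
\]
By \eqref{eq:fisher}, $\E F^2\lesssim Mt^{1/12}$.

\smallskip\noindent\emph{Proof of (ii).}
For a unit vector $e$, the Poincar\'e inequality for $Y$ gives
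\[
1-t\le\Var\langle e,\bar q\rangle\le C\,\E|Je|^2\le C\,e^T(\E J)e .
\]
Thus $\E J\ge2c_0I$ for a universal $c_0$. Put $\xi=(\bar q+\bg'')/\sqrt{1-c_0t}$, where $\bg''$ is an independent centered Gaussian vector of covariance $t(\E J-c_0I)$. This vector is isotropic and has a density. It is regular because $\bar q$ is a $1$-Lipschitz function of $Y$.

It remains to compare the thin-shell variances. We have $|q|^2-|\bar q|^2=2\sqrt t\langle\bar q,\chi\rangle+t|\chi|^2$. The first term has variance at most $4tM$. For the second, $\Var(|\chi|^2\mid Y)\le4M$, and $\Var\Tr J\le4M$ by \eqref{eq:poincareP}. So $|q|^2-|\bar q|^2$ has variance $O(tM)$. The same is true of $|\bar q+\bg''|^2-|\bar q|^2$. Hence $|\sqrt{\theta(\xi)}-\sqrt\theta|\lesssim\sqrt t$.\qed

\section{Proof of Lemma~\ref{lem:size}}\label{app:size}

Let $G=G_{n_0}(w)$ with $w$ as in \eqref{eq:far}. Put $m=m_{n_0}(w)$ and $b=ym/(1+ym)$. Subscripts $1,2$ on $G,m,b$ refer to $w_1,w_2$, and all sums run over $\cG$. Overwhelmingly, $G$ and its minors with one or two deleted columns have bounded norm. By Lemma~\ref{lem:iso}(ii) and the Sherman--Morrison formula,
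\begin{equation}\label{eq:B1}
Gx_a=\frac{G^{(a)}x_a}{d_a},\qquad d_a=1+ym+O_\prec(N^{-1/2}),\qquad x_a^TGx_a=b+O_\prec(N^{-1/2}).
\end{equation}
Put $\delta_a^2=(1+\Tr|D_a|)/N\lesssim1$. By Lemma~\ref{lem:interp}(iii) and independence,
\begin{equation}\label{eq:B2}
\delta_a=O_2(\delta),\qquad D_a,\ \Tr D_a=O_2(\delta\sqrt N),\qquad\sum_aD_a,\ \sum_a\Tr D_a=O_2(\delta N).
\end{equation}

Given $(x_a,D_a)$, apply Lemma~\ref{lem:iso}(ii) to $x_a$ and each eigenvector of $D_a$. This gives $\bigl||D_a|^{1/2}(G^{(a)}-m)x_a\bigr|\prec\delta_a$. Since $\sum_ax_a^TD_ax_a=\beta|\cG|+O_2(\sqrt N)$, it follows that
\begin{equation}\label{eq:B3}
\sum_ax_a^TG_1^{(a)}D_aG_2^{(a)}x_a=\beta|\cG|m_1m_2+O_2(\delta N).
\end{equation}

Next let $t_a=\Tr D_aG$ and $t_a^\circ=\Tr D_aG^{(a)}$, so that $t_a=t_a^\circ-x_a^TG^{(a)}D_aG^{(a)}x_a/d_a$. By Lemma~\ref{lem:interp}(iii), both are $O_2(\delta\sqrt N)$. The variable $t_a^\circ$ is centered given the other columns and their matrices $D$. So for $a\ne a'$,
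\[
\E\,t_a^\circ\overline{t_{a'}^\circ}=\E\Bigl[\Tr D_a(G^{(a)}-G^{(aa')})\cdot\overline{\Tr D_{a'}(G^{(a')}-G^{(aa')})}\Bigr].
\]
Up to a bounded factor, the first trace is $x_{a'}^TG^{(aa')}D_aG^{(aa')}x_{a'}\prec\delta_a^2\lesssim\delta_a$, by \eqref{eq:qf}. The second is similar, so the expectation is $O_\prec(\delta^2)$. Therefore $\sum_at_a^\circ=O_2(\delta N)$, and \eqref{eq:B3} gives
\begin{equation}\label{eq:B4}
\sum_at_a=-\frac{\beta|\cG|m^2}{1+ym}+O_2(\delta N).
\end{equation}
Finally, $\sum_{a'}\langle x_a,x_{a'}\rangle^2=x_a^TSx_a\prec1$. By Schur's test, for any scalars or matrices $C_a$,
\begin{equation}\label{eq:B5}
\Bigl\|\sum_ax_ax_a^T\otimes C_a\Bigr\|_\HS^2\prec\sum_a\|C_a\|_\HS^2 .
\end{equation}

\smallskip\noindent\emph{At most one contracted pair.}
In this case the second term of \eqref{eq:T} contributes $O_2(\sqrt N)$, since $\|S\|_\op\prec1$. Consider the first term. With no contraction, or with the pair $(34)$, it is $O_2(\delta N)$ by \eqref{eq:B5}, applied with $C_a=D_a$ or $C_a=t_a$. With the pair $(12)$ it equals
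\[
b\sum_aD_a+\sum_aO_\prec(N^{-1/2})D_a=O_2(\delta N),
\]
by \eqref{eq:B1} and \eqref{eq:B2}. With a mixed pair such as $(13)$ it equals $\sum_ax_a(D_aGx_a)^T$, whose norm is at most $\|S\|_\op^{1/2}(\sum_a|D_aGx_a|^2)^{1/2}\prec\sqrt N$. All these bounds are $O_2(\delta N)$.

\smallskip\noindent\emph{Two contracted pairs.}
For $(13)(24)$ and $(14)(23)$, the first term of \eqref{eq:T} gives $\beta|\cG|b_1b_2/y^2+O_2(\delta N)$, by \eqref{eq:B1} and \eqref{eq:B3}. The square bracket in \eqref{eq:T} gives
\[
\Tr SG_1\cdot\Tr SG_2+O_\prec(N)=|\cG|^2b_1b_2+O_\prec(N^{3/2}),
\]
so the main terms cancel. For $(12)(34)$, by \eqref{eq:B1} and \eqref{eq:B4}, the first term gives $-\beta|\cG|b_1m_2^2/(1+ym_2)+O_2(\delta N)$. The square bracket gives
\[
|\cG|^2b_1(b_2-ym_2)+O_\prec(N^{3/2})=-|\cG|^2b_1\frac{y^2m_2^2}{1+ym_2}+O_\prec(N^{3/2}),
\]
and the main terms cancel again. Thus $\cT$ has size $\delta N$.

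\smallskip\noindent\emph{The other two tensors.}
Every contraction of $N^{-1}I_{12}A_{34}$ has norm $O_\prec(\|A\|_\HS+|\Tr AG|)$, where $G$ is one of the resolvents used. It suffices to show that $A$ and $\Tr AG$ are $O_2(N)$. For $A=\sum_aD_a$ this follows from \eqref{eq:B2} and \eqref{eq:B4}. For $A=\sum_a(\Tr D_a)x_ax_a^T$ it follows from \eqref{eq:B2}, \eqref{eq:B5} and the expansion $\Tr AG=\sum_a(b+O_\prec(N^{-1/2}))\Tr D_a$.\qed

\end{document}
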